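\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\D}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\wh}{\widehat}
\newcommand{\td}{\widetilde}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\isom}{Isom}
\DeclareMathOperator{\nil}{Nil}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Diffeomorphism groups of Nil-manifolds]{Diffeomorphism groups of non-Haken Nil-manifolds via least area tori}
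\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be a closed non-Haken $3$-manifold with a $\nil$-metric. Bamler and Kleiner used singular Ricci flow to prove that the inclusion $\isom(X)\hookrightarrow\Diff(X)$ is a homotopy equivalence. We give a short proof that uses no Ricci flow. It rests on least area tori and the classical theory of Haken manifolds.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Given a closed smooth $3$-manifold $X$, let $\Diff(X)$ be its diffeomorphism group, with the $C^\infty$-topology. This paper gives a new proof of the following result:

\begin{theorem}[\cite{BK}]
\label{thm_main}
Let $X$ be a closed, connected, non-Haken $3$-manifold, and let $g_X$ be a Riemannian metric on $X$ that is locally isometric to $\nil$. Then the inclusion $\isom(X,g_X)\hookrightarrow\Diff(X)$ is a homotopy equivalence.
\end{theorem}

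\noindent
This was the last case needed to determine the homotopy type of $\Diff(X)$ for closed, orientable, prime $X$; see \cite{BK,MS} for the history.

The word ``non-Haken'' is missing from the statement of \cite[Theorem~1.1]{BK}, but it is assumed in the abstract and in the proof there. It cannot be dropped: a circle bundle over a torus has infinite mapping class group, whereas its isometry group is compact. For Haken $\nil$-manifolds, the inclusion of identity components is a homotopy equivalence by \cite{Hat76,Iva,Hat83}.

The only earlier proof that we know of is the one in \cite{BK}. It uses the existence, uniqueness and stability of singular Ricci flows, the long-time analysis of \cite{Bam}, collapsing theory, and the stability of almost flat metrics under the flow. The proof below uses only results that were available by 1985. Apart from the Haken case, its main input is the theorem of Freedman, Hass and Scott on intersections of least area surfaces.

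The idea is as follows. The manifold $X$ has a cover $W\cong\C\times S^1$ whose deck group is a crystallographic group of $\C$, containing a rotation of order $3$, $4$ or $6$. We must fill in a sphere of circle actions on $X$ by a disk of circle actions. We first fill in the corresponding sphere of metrics, and take least area tori in a finite cover. A rotation of order $3$ produces tori in three directions, and their triple points keep us from reading off a Seifert fibration. We make no attempt to remove the triple points. Instead, we combine the tori into an equivariant map $p:W\to\C$ by a finite Fourier sum. In the real part of this sum one of the three directions has coefficient zero, and as a result the regular levels of $\re p$ are incompressible tori. The map $p$ need not be a fibration. However, its essential regular fibers lie on these tori, so any finitely many of them have a Seifert fibered complement in $X$. This complement is Haken, so the circle actions having the given fibers as orbits form a contractible space. An induction over the simplices of the disk finishes the proof.

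The scheme of filling in a sphere of metrics, extracting solid tori from least area surfaces, and inducting over cells is due to Gabai \cite{Gab}. McCullough and Soma \cite{MS} adapted it to Seifert manifolds over hyperbolic orbifolds; they point out that their method does not extend to $\nil$. Least area tori were applied to non-Haken Seifert manifolds by Scott \cite{Sco83}. The fact that homotopic diffeomorphisms of $X$ are isotopic is due to Scott \cite{Sco85} and Boileau--Otal \cite{BO}; we recover it without using it. Working with several regular values at once is a device of Hatcher \cite{Hat76}. An equivariant map from a finite cover of $X$ to a torus also appears in \cite{BK}, where it is built from harmonic forms of an almost flat metric. The new ingredients here are the map $p$ and the use of its essential fibers, in Subsection~\ref{subsec_maps}.

\section{Preliminaries}

From now on $(X,g_X)$ is as in Theorem~\ref{thm_main}. Spaces of smooth maps carry the $C^\infty$-topology, ``contractible'' means weakly contractible, and $S^1=\R/\Z$.

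\subsection{Nil geometry}

A reference for the following facts is \cite{ScoG}. We write $\nil=\C\times\R$, with the product
\[ (z,s)(z',s')=\big(z+z',\,s+s'+\tfrac12\im(\bar zz')\big) \]
and the left-invariant metric that is standard at the origin. The automorphisms of $\nil$ are the maps
\begin{equation}\label{eq_aut}
(z,s)\longmapsto\big(Az,\,(\det A)s+\ell(z)\big),
\end{equation}
where $A\in\operatorname{GL}(2,\R)$ and $\ell$ is real linear. The isometry group is generated by the left translations and the automorphisms with $A\in O(2)$, $\ell=0$. It acts isometrically on $\C$, and the kernel of this action consists of the vertical translations.

Write $X=\nil/\Ga$. The vertical translations in $\Ga$ form an infinite cyclic group $\langle h\rangle$, the quotient $G:=\Ga/\langle h\rangle$ is a crystallographic group of $\C$ without reflections, and $X$ is Seifert fibered over $O:=\C/G$. Unless $O$ is a sphere with three cone points, it contains a two-sided simple closed geodesic that misses the cone points, and over this lies an incompressible torus. As $X$ is non-Haken, we may therefore assume after a conjugation that
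\[ G=\La\rtimes\langle\sigma\rangle,\qquad \sigma(z)=\zeta z,\qquad \zeta=e^{2\pi i/n},\qquad n\in\{3,4,6\}, \]
where the translation lattice $\La$ is a real multiple of $\Z[\zeta]$. The centralizer of $G$ in $\isom(\C)$ is trivial, and $\langle h\rangle$ is the center of $\Ga$. The vertical translations induce an isometric $S^1$-action $\rho_X$ on $X$ whose orbits represent $h$.

We will use the covers
\[ W:=\nil/\langle h\rangle\;\longrightarrow\; Y:=W/\La\;\longrightarrow\; X=W/G \]
and the $G$-equivariant projection $p_X:W\to\C$. Note that $W\cong\C\times S^1$.

Let $\DD\subset\Diff(X)$ be the subgroup of diffeomorphisms that are homotopic to the identity. Every $\phi\in\DD$ has a unique lift to $W$ that commutes with $G$, which we again call $\phi$. We regard $S^1$ as a subgroup of $\DD$ via $\rho_X$. The following reduction uses the same rigidity argument as \cite[Subsection~2.1]{BK}.

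\begin{lemma}
\label{lem_reduction}
Theorem~\ref{thm_main} holds if $\pi_k(S^1)\to\pi_k(\DD)$ is surjective for all $k\geq0$.
\end{lemma}

\begin{proof}
By \cite{Aus,LR}, every automorphism of $\Ga$ is conjugation by a map $\Phi$ that is the composition of a left translation and an automorphism \eqref{eq_aut}. The latter normalizes the group of rotations $(z,s)\mapsto(\zeta^jz,s)$. Since $n\geq3$, this forces $\ell=0$ and $A$ to be conformal. As $\Phi$ descends to a diffeomorphism of $X$, its Jacobian $(\det A)^2$ equals $1$. So $\Phi$ is an isometry. Because $X$ is aspherical, it follows that every coset of $\DD$ in $\Diff(X)$ contains an isometry.

An isometry in $\DD$ has a lift that centralizes $\Ga$, and this lift must be a vertical translation. Hence $\isom(X,g_X)\cap\DD=S^1$. Finally, $\pi_1(S^1)\to\pi_1(\DD)$ is injective, since evaluation at a point sends the generator to $h$. So under our assumption the inclusion $\isom(X,g_X)\to\Diff(X)$ is a weak homotopy equivalence. This suffices, because $\Diff(X)$ has the homotopy type of a CW complex \cite{Pal}.
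\end{proof}

\subsection{Spaces of circle actions}

We need the following classical results.

\begin{theorem}
\label{thm_haken}
Let $M$ be a compact, connected, orientable, irreducible $3$-manifold with non-empty boundary. Then:
\begin{enumerate}
\item If $\pi_1(M)$ has non-trivial center, then $M$ is Seifert fibered \cite{WalZ}.
\item Two Seifert fibrations of $M$ that agree on $\D M$ are isotopic rel $\D M$ \cite{WalK}, \cite[Chapter~VI]{Jac}.
\item The diffeomorphisms of $M$ that fix $\D M$ pointwise and are homotopic to the identity rel $\D M$ form a contractible group \cite{Wal68,Hat76,Iva,Hat83}.
\end{enumerate}
\end{theorem}

We also need the $2$-dimensional analog of Assertion~(3); see \cite{EE,ES}, and \cite{MH} for cone points. Let $O'$ be either $O$ or a compact, connected, orientable, hyperbolic $2$-orbifold with non-empty boundary. Then the group $\EE(O')$ of diffeomorphisms of the universal cover of $O'$ that commute with the deck group and fix the boundary pointwise is contractible. As usual, in all these statements conditions along the boundary may be imposed to infinite order.

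Let $\A$ be the space of smooth $S^1$-actions on $X$ whose orbits, as parametrized loops, represent $h$. Such an action has no fixed points, so it defines a Seifert fibration. The group $\DD$ acts on $\A$ by conjugation, $\rho\mapsto\phi_*\rho$.

A {\bf partial action} is a non-empty disjoint union $N\subset X$ of finitely many solid tori, together with a free $S^1$-action on $N$ whose orbits represent $h$. We let $\A(N)\subset\A$ be the subspace of actions that extend it. Put $M:=X\setminus\Int N$, and let $\wh M$ be its preimage in $Y$. We call $N$ {\bf vertical} if $\wh M$ is a circle bundle over a torus with holes, whose boundary fibers are isotopic in $\D\wh M$ to the lifted orbits.

The next lemma is a version for circle actions of the contractibility of spaces of Seifert fibrations of Haken manifolds \cite{HKMR}.

\begin{lemma}
\label{lem_actions}
\leavevmode
\begin{enumerate}
\item The map $\DD\to\A$, $\phi\mapsto\phi_*\rho_X$, is a fiber bundle over a union of components of $\A$. The inclusion of $S^1$ into the fiber over $\rho_X$ is a weak homotopy equivalence.
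\item If $N$ is a vertical partial action, then $\A(N)$ is non-empty and contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be vertical. We first show that $\A(N)\neq\emptyset$. The manifold $\wh M$ is irreducible with incompressible boundary, and hence so is $M$. We have $\pi_1(\wh M)=F\times\langle h'\rangle$, where $F$ is free and non-abelian and $h'$ is the fiber class. Being the center of a normal subgroup, $\langle h'\rangle$ is normal in $\pi_1(M)$. It is even central, as it maps isomorphically to $\langle h\rangle\subset\Ga$. So $M$ is Seifert fibered by Theorem~\ref{thm_haken}(1). A power of its regular fiber generates a normal cyclic subgroup of $\pi_1(\wh M)$, which must lie in $\langle h'\rangle$. Thus on $\D M$ the fibers are isotopic to the orbits, and after an isotopy we obtain a Seifert fibration of $X$ that extends the one on $N$. Its regular fibers represent $h^{\pm1}$. Orienting them by $h$ and parametrizing them yields an element of $\A(N)$.

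We now treat both assertions together, by allowing $N=\emptyset$ and $M=X$. Fix $\rho\in\A(N)$, with $\rho=\rho_X$ if $N=\emptyset$. Let $\DD_N$ be the group of diffeomorphisms of $X$ that fix $N$ pointwise and are homotopic to the identity on $M$ rel $\D M$. Let $\CC_N\subset\DD_N$ be the stabilizer of $\rho$.

For $\rho'\in\A(N)$ close to $\rho$, let $\psi(q)$ be the center of mass of the loop $\theta\mapsto\rho(-\theta,\rho'(\theta,q))$ with respect to a $\rho$-invariant metric \cite{GK}. Then $\psi$ lies in $\DD_N$, depends continuously on $\rho'$, and satisfies $\psi_*\rho'=\rho$. The same works near any other action. So the $\DD_N$-orbits in $\A(N)$ are open, and hence closed, and $\DD_N$ is a bundle with fiber $\CC_N$ over the orbit of $\rho$.

Next we determine $\CC_N$. Passing to the orbifold $O':=M/\rho$ gives a homomorphism $\CC_N\to\EE(O')$. It is a fibration, since isotopies of $O'$ can be lifted using an invariant connection. So $\CC_N$ is weakly equivalent to the kernel. An element of the kernel has the form $q\mapsto\rho(f(q),q)$ for a smooth invariant function $f:X\to S^1$ that vanishes on $N$. If $N=\emptyset$, then $f$ lifts to $\R$, because $O$ is a sphere. So the kernel is $C^\infty(O)/\Z$, which deformation retracts to $S^1$. This proves Assertion~(1). If $N\neq\emptyset$, then such a map changes the homotopy class of a path in $M$ with endpoints on $\D M$ by $(h')^{\pm m}$, where $m$ is the winding number of $f$ along the path. So it belongs to $\DD_N$ exactly if $f$ lifts to a real function vanishing on $N$. These functions form a vector space, so $\CC_N$ is contractible.

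For $N\neq\emptyset$ the group $\DD_N$ is contractible by Theorem~\ref{thm_haken}(3). It remains to see that it acts transitively on $\A(N)$. By Theorem~\ref{thm_haken}(2), any $\rho'\in\A(N)$ is conjugate under $\DD_N$ to an action with the same oriented orbits as $\rho$. Interpolating linearly between the two $1$-forms $d\theta$ along the orbits joins this action to $\rho$ by a path in $\A(N)$. Since the $\DD_N$-orbits are open, Assertion~(2) follows.
\end{proof}

\subsection{Least area tori}

Set $\beta:=\pi/4$ if $n=4$ and $\beta:=\pi/6$ if $n=3,6$, and define
\[ \ell_\pm(z):=\re(e^{\pm i\beta}z),\qquad\text{so that}\qquad \ell_++\ell_-=2\cos\beta\cdot\re. \]
Each of $\ell_+$, $\ell_-$, $\re$ maps $\La$ to a discrete subgroup of $\R$. So the functions $\ell_\pm\circ p_X$ induce two fibrations of $Y$ over circles, whose fibers are incompressible tori. We coorient the fibers in the direction in which these functions increase.

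Let $g$ be a metric on $X$, pulled back to $Y$. A {\bf $(\pm)$-torus} for $g$ is a torus in $Y$ that has least area among all maps homotopic to a fiber of $\ell_\pm\circ p_X$. It inherits a coorientation. A component of its preimage in $W$ is called a {\bf $(\pm)$-annulus}. For $g=g_X$ the fibers themselves are $(\pm)$-tori, since they are calibrated by the closed forms $*d(\ell_\pm\circ p_X)$.

\begin{theorem}[\cite{SY,FHS,Sch}]
\label{thm_fhs}
For every metric $g$ on $X$ the following holds:
\begin{enumerate}
\item Tori of both signs exist and are embedded. Two tori of the same sign are disjoint or equal.
\item A $(+)$-annulus and a $(-)$-annulus meet transversely, in a single circle, which is essential in $W$.
\item If $g_i\to g$ and $T_i$ is a $(\pm)$-torus for $g_i$, then a subsequence of the $T_i$ converges smoothly to a $(\pm)$-torus for $g$.
\end{enumerate}
\end{theorem}

Assertion~(1) is \cite{SY} and \cite[Theorems~5.1, 6.2]{FHS}; a double cover of a one-sided surface cannot occur, because the fibers are non-zero in homology. Assertion~(2) is the one-line property of least area tori \cite[\S6]{FHS}. We recall the reason for it: the annuli minimize area and have compact intersection, two circles of intersection would give disks or annuli that could be exchanged and rounded off, and a tangency would give two circles after a small perturbation. For Assertion~(3), the $T_i$ have bounded area and, being stable, bounded curvature \cite{Sch}. So they subconverge as immersions, and the limit has least area.

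Note that $\ell_\pm\circ p_X$ is bounded on each $(\pm)$-annulus. Such an annulus separates $W$, and the points where $\ell_\pm\circ p_X$ is large lie on its positive side. In particular, the annuli of each sign are linearly ordered.

A vector field $Z$ on $Y$ is {\bf escaping} if, along every orbit of its lift to $W$, the function $\re p_X$ tends to $+\infty$ in forward time and to $-\infty$ in backward time. It is {\bf adapted to $g$} if it is escaping and positively transverse to all $(+)$-tori and all $(-)$-tori for $g$. By Theorem~\ref{thm_fhs}(3), it is then also adapted to all metrics near $g$.

\begin{lemma}
\label{lem_adapted}
Every metric $g$ on $X$ has an adapted vector field.
\end{lemma}

\begin{proof}
Let $K\subset Y$ be the union of the tori of both signs. By Theorem~\ref{thm_fhs}, it is compact, and each point of $Y$ lies on at most two of the tori, which are then transverse. So, using Theorem~\ref{thm_fhs}(3), we can find near each point a vector field that is positively transverse to all the tori. A partition of unity gives such a field $Z_0$ on $Y$.

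We modify $Z_0$ away from $K$ so that every orbit meets $K$. By transversality, the points whose orbits miss $K$ form a closed set. So they lie in finitely many components $Q$ of $Y\setminus K$. A lift of $Q$ to $W$ lies between two consecutive $(+)$-annuli and between two consecutive $(-)$-annuli. By Theorem~\ref{thm_fhs}(2), these four annuli cut out a compact region whose boundary is a torus made up of four essential annuli. Since $W\cong\C\times S^1$, this region is a solid torus, and its corner circles are longitudes. Its interior is the lift of $Q$, and being bounded, it projects injectively to $Y$.

Identify the region with $[0,1]^2\times S^1$, with coordinates $(x_+,x_-,\theta)$, so that the $(\pm)$-annuli are given by $x_\pm\in\{0,1\}$ and are cooriented by $dx_\pm$. For some $\eps>0$ we have $dx_\pm(Z_0)>0$ wherever $x_\pm\notin(\eps,1-\eps)$. On $Q$ we replace $Z_0$ by
\[ Z:=(1-\chi)Z_0+\chi\,(\D_{x_+}+\D_{x_-}), \]
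where $\chi:Q\to[0,1]$ has compact support and equals $1$ on $[\eps,1-\eps]^2\times S^1$. We still have $dx_\pm(Z)>0$ wherever $x_\pm\notin(\eps,1-\eps)$, so an orbit through such a point leaves $Q$ in forward or backward time. No orbit stays in the remaining part of $Q$, where $dx_+(Z)=1$. After doing this in each of the finitely many $Q$, we have a field $Z$ all of whose orbits meet $K$.

By compactness of $Y$, there are finitely many of the tori such that every sufficiently long orbit segment meets one of them. An orbit in $W$ crosses each annulus at most once, and only in the positive direction. So a forward orbit crosses infinitely many lifts of a single torus, in increasing order. Hence one of the functions $\ell_\pm\circ p_X$ tends to $+\infty$ along it. The other is bounded below, since the orbit stays on the positive side of some annulus of the other sign. Therefore $\re p_X\to+\infty$. Backward orbits are treated in the same way.
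\end{proof}

\subsection{Equivariant maps to the plane}
\label{subsec_maps}

In the following, $p:W\to\C$ denotes a smooth $G$-equivariant map. The difference $p-p_X$ is $\La$-invariant and hence bounded, so $p$ is proper. Given a vector field $Z$ on $Y$, we call $p$ {\bf $Z$-monotone} if $w:=\re p$ satisfies
\[ dw(Z)>0\qquad\text{at every point where } dw\neq0. \]
This condition is preserved under convex combinations. The next lemma is the key step.

\begin{lemma}
\label{lem_monotone}
If finitely many vector fields $Z_i$ are adapted to the same metric $g$, then there is an equivariant map $p$ that is $Z_i$-monotone for all $i$.
\end{lemma}

\begin{proof}
Pick a $(+)$-torus $T$ and a thin collar around it. Since $T$ is homologous to a fiber of $\ell_+\circ p_X$, there is a smooth function $u:W\to\R$ such that $u-\ell_+\circ p_X$ is $\La$-invariant, $u$ is locally constant outside the lifts of the collar, and $u$ is a non-decreasing function of the collar coordinate inside each lift. Put $\eta_j:=e^{i\beta}\zeta^j$ and
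\begin{equation}\label{eq_fourier}
p:=\frac2n\sum_{j=0}^{n-1}\bar\eta_j\;u\circ\sigma^j.
\end{equation}
Then $p\circ\sigma=\zeta p$. If we substitute $\ell_+\circ p_X$ for $u$ in \eqref{eq_fourier}, we obtain $p_X$, because $\frac2n\sum_j\bar\eta_j\re(\eta_jz)=z$ for $n\geq3$. So $p-p_X$ is $\La$-invariant, and $p$ is equivariant.

We have
\[ \re p=\frac2n\sum_{j=0}^{n-1}u_j,\qquad u_j:=(\re\eta_j)\;u\circ\sigma^j. \]
By the choice of $\beta$, each $\eta_j$ is either purely imaginary or one of the four numbers $e^{\pm i\beta}$, $-e^{\pm i\beta}$. In the first case $u_j=0$. In the second case $u_j-\cos\beta\cdot\ell_\pm\circ p_X$ is $\La$-invariant, for the sign appearing in the exponent. As $\sigma$ acts isometrically on $(Y,g)$, the torus $\sigma^{-j}(T)$ is then a $(\pm)$-torus. The form $du_j$ is supported in a collar of this torus, where it is a non-negative multiple of the differential of the positively oriented collar coordinate. So if the collar is thin enough, then $du_j(Z_i)>0$ wherever $du_j\neq0$, for all $i$ and $j$. This property passes to the sum.
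\end{proof}

We call $v\in\C$ a {\bf generic value} of $p$ if it has trivial stabilizer in $G$, it is a regular value of $p$, and $\re(\gamma v)$ is a regular value of $\re p$ for all $\gamma\in G$. Modulo $\La$ these are finitely many conditions. So genericity is an open condition on $(p,v)$, and by Sard's theorem it holds for almost every $v$.

Let $B\subset\C$ be a closed disk of generic values that is disjoint from its other $G$-translates. Then $p^{-1}(B)$ is a finite union of solid tori, fibered by $p$, and it embeds in $X$. We let $N(p,B)\subset X$ be the image of those solid tori whose fibers are essential in $W$.

\begin{lemma}
\label{lem_vertical}
Suppose that $p$ is $Z$-monotone for an escaping vector field $Z$. Let $B_1,\dots,B_m$, $m\geq1$, be closed disks of generic values such that the disks $\gamma B_j$, $\gamma\in G$, are pairwise disjoint. Then:
\begin{enumerate}
\item $N:=\bigcup_jN(p,B_j)$ is non-empty and its fibers represent $h^{\pm1}$.
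\item If we orient the fibers by $h$ and parametrize them at constant speed in any metric on $X$, then $N$ becomes a vertical partial action.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $w=\re p$ descends to a proper function on the infinite cyclic cover $\td Y:=W/(\La\cap i\R)\cong T^2\times\R$ of $Y$. Along each orbit of $Z$ it is non-decreasing and runs from $-\infty$ to $+\infty$. So a regular level $F_c=\{w=c\}\subset\td Y$ meets each orbit exactly once, transversely, and the flow identifies $\td Y$ with $F_c\times\R$. It follows that $F_c$ is a torus, that $F_c\hookrightarrow\td Y$ is a homotopy equivalence, and that the region between two regular levels is a product.

The preimage of $F_c$ in $W$ is therefore an annulus whose core represents $h^{\pm1}$, and $\im p$ tends to $+\infty$ at one of its ends and to $-\infty$ at the other. If $v$ is generic and $\re v=c$, then $p^{-1}(v)$ is a union of circles in this annulus that separates the two ends. So at least one of these circles is essential, and each essential one is a core. This proves Assertion~(1).

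Let $v_j$ be the center of $B_j$, and let $L\subset Y$ be the image of all essential circles in the sets $p^{-1}(\gamma v_j)$, $\gamma\in G$. By equivariance, the preimage of $N$ in $Y$ is a tubular neighborhood of $L$. The link $L$ lies on finitely many disjoint tori, namely the images of the levels $F_c$ with $c=\re(\gamma v_j)$, and these cut $Y$ into copies of $T^2\times[0,1]$. Fiber each of these tori by circles in the class $h$, in such a way that the components of $L$ are fibers, and extend over the product regions. This makes $Y$ a circle bundle over a torus in which $L$ is a union of fibers. So the exterior of $L$ is a circle bundle over a torus with holes, and its boundary fibers are isotopic to the push-offs of $L$ along the level tori. The fibers of $p$ give the same push-offs, because $p^{-1}(v)$ and $p^{-1}(v+is)$, $s\in\R$, lie in the same level of $w$. This proves Assertion~(2).
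\end{proof}

\section{Proof of Theorem~\ref{thm_main}}

Let $k\geq0$, let $D$ be the closed unit disk in $\R^{k+1}$, and let $(\phi_t)_{t\in\D D}$ be a smooth family in $\DD$. We will extend the family of actions
\[ \rho_t:=(\phi_t)_*\rho_X,\qquad t\in\D D, \]
to a continuous map $D\to\A$. By Lemma~\ref{lem_actions}(1) and the exact homotopy sequence, this shows that $\pi_k(S^1)\to\pi_k(\DD)$ is surjective. The theorem then follows from Lemma~\ref{lem_reduction}.

Choose a smooth family of metrics $(g_t)_{t\in D}$ on $X$ with $g_t=(\phi_t)_*g_X$ for $t\in\D D$.

\begin{claim}
There is a smooth family of equivariant maps $p_t:W\to\C$, $t\in D$, each of which is monotone for some escaping vector field, such that $p_t=p_X\circ\phi_t^{-1}$ for $t\in\D D$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem_adapted} and the openness of adaptedness, we can cover $D$ by finitely many compact sets $D_i$ and find vector fields $Z_i$ such that $Z_i$ is adapted to $g_t$ for all $t\in D_i$. Call an equivariant map {\bf admissible at $t$} if it is $Z_i$-monotone for every $i$ with $t\in D_i$. The maps admissible at $t$ form a convex set, which is non-empty by Lemma~\ref{lem_monotone}. Since the $D_i$ are closed, a map that is admissible at $t$ is also admissible at all nearby parameters.

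For $t\in\D D$ put $q_t:=p_X\circ\phi_t^{-1}$. The functions $\ell_\pm\circ q_t$ have no critical points, and their level sets are $(\pm)$-annuli for $g_t$. So $d(\re q_t)(Z_i)>0$ everywhere if $t\in D_i$. By compactness, $q_{t/|t|}$ is admissible at $t$ for all $t$ in a neighborhood of $\D D$. A partition of unity on $D$ now combines this family with finitely many locally constant choices in the interior, and gives a family $p_t$ that is admissible at every $t$.
\end{proof}

Since generic values exist and genericity is open, there are a finite open cover $\{U_j\}$ of $D$ and closed disks $B_j\subset\C$ such that $B_j$ consists of generic values of $p_t$ for all $t\in U_j$. After replacing each $B_j$ by a suitable smaller disk inside it, we may assume that the disks $\gamma B_j$ are pairwise disjoint.

Triangulate $D$ so finely that each closed simplex $\tau$ lies in some $U_j$. For $t\in\tau$ define
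\[ N_\tau(t):=\bigcup_{j\,:\,\tau\subset U_j}N(p_t,B_j), \]
with the action that runs through the fibers at constant $g_t$-speed in the direction of $h$. By Lemma~\ref{lem_vertical} this is a vertical partial action. It depends smoothly on $t\in\tau$, because the $B_j$ consist of regular values. If $\tau'$ is a face of $\tau$ and $t\in\tau'$, then $N_{\tau'}(t)\supset N_\tau(t)$, and so
\begin{equation}\label{eq_faces}
\A(N_{\tau'}(t))\subset\A(N_\tau(t)).
\end{equation}

We construct $\rho_t$ by induction over the skeleta, subject to the condition
\[ \rho_t\in\A(N_\tau(t))\qquad\text{for all } t\in\tau. \]
For $\tau\subset\D D$ the given actions satisfy this condition, since they run through the fibers of $p_t=p_X\circ\phi_t^{-1}$ at constant $g_t$-speed. Let $\tau$ be any other simplex, and suppose that $\rho_t$ has been constructed on $\D\tau$. Fix $t_0\in\tau$. As $\tau$ is contractible, the isotopy extension theorem gives a continuous family $\psi_t\in\DD$, $t\in\tau$, that carries $N_\tau(t_0)$ with its action to $N_\tau(t)$ with its action. By \eqref{eq_faces}, the formula $t\mapsto(\psi_t^{-1})_*\rho_t$ defines a map $\D\tau\to\A(N_\tau(t_0))$. The target is non-empty and contractible by Lemma~\ref{lem_actions}(2), so this map extends over $\tau$. Conjugating back by $\psi_t$ defines $\rho_t$ on $\tau$. This completes the induction and the proof of Theorem~\ref{thm_main}. \qed

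\end{document}
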